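\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title[Minimal flows in dimension at least four]{Minimal flows on closed manifolds of dimension at least four: sections, plugs and entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\To}{T^{\circ}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\br}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\begin{document}

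\begin{abstract}
We show that every nonsingular vector field on a closed connected manifold of dimension at least four is homotopic to a $C^\infty$ vector field all of whose orbits are dense.
Such a manifold therefore carries a smooth minimal flow if and only if its Euler characteristic vanishes.
In particular, the analogue of Gottschalk's conjecture fails on every sphere $S^5,S^7,S^9,\dots$.
The flows can be chosen with zero topological entropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

A classical way to understand a flow is to cut it along a global section and study the return map.
On a closed manifold with vanishing first Betti number such a section must have a boundary, and this boundary is a proper closed invariant set.
Reeb flows in dimension three are well supplied with such sets.
They have periodic orbits, by Taubes~\cite{taubes}.
Colin, Dehornoy, Hryniewicz and Rechtman~\cite{CDHR}, and independently Contreras and Mazzucchelli~\cite{CM}, proved that generically some of these orbits bound a Birkhoff section.
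It is also shown in~\cite{CDHR} that the topological entropy is generically positive.

One would like to know how much of this structure comes from the contact form, and how much is forced on all flows by the topology of the manifold.
Periodic orbits are not forced, by the work of Wilson~\cite{wilson}, Schweitzer~\cite{schweitzer} and K.~Kuperberg~\cite{kuperberg}.
However, their plugs only trade periodic orbits for other proper closed invariant sets.
A flow without any nonempty proper closed invariant set, that is, a flow all of whose orbits are dense, is called \emph{minimal}.
The question of which manifolds carry minimal flows goes back to Gottschalk~\cite{gottschalk}, and the statement that $S^3$ does not is known as Gottschalk's conjecture.
An obvious necessary condition is that the Euler characteristic vanish.
Our main result says that from dimension four on there is no other.

\begin{theorem}\label{thm:main}
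Let $M$ be a closed connected manifold with $\dim M\geq 4$.
Every nonsingular vector field on $M$ is homotopic, through nonsingular vector fields, to a $C^\infty$ vector field whose flow is minimal and has zero topological entropy.
\end{theorem}

\begin{corollary}\label{cor:spheres}
Every sphere of odd dimension at least five carries a $C^\infty$ minimal flow.
\end{corollary}

It is classical that the time-$t$ map of a minimal flow is minimal for all but countably many $t$.
Together with the theorems of Poincar\'e--Hopf and Lefschetz, this gives the following classification.

\begin{corollary}\label{cor:classification}
For a closed connected manifold $M$ of dimension at least four, the following are equivalent:
\begin{itemize}
\item[(i)] $\chi(M)=0$;
\item[(ii)] $M$ carries a $C^\infty$ minimal flow;
\item[(iii)] $M$ carries a $C^\infty$ minimal diffeomorphism isotopic to the identity.
\end{itemize}
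\end{corollary}

The closest earlier results are those of Fathi and Herman~\cite{FaH}, based on the method of Anosov and Katok~\cite{AK}.
They give minimal diffeomorphisms on manifolds with a locally free circle action, and minimal flows on manifolds with a locally free action of the $2$-torus.
Spheres have no action of the second kind.
To our knowledge, no sphere of dimension greater than one was known to carry a minimal flow.
For foliations of codimension one, an analogue of Theorem~\ref{thm:main} in the same range of dimensions is due to Meigniez~\cite{meigniez}.
In the opposite direction, Fish and Hofer~\cite{FH} proved that the flow on a compact regular energy level in $\R^4$ is never minimal.

\begin{remark}
We do not settle Gottschalk's conjecture on $S^3$.
The proof uses repeatedly that generic arcs in a transverse hypersurface are disjoint and do not separate it, and this fails in dimension three.
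We also do not claim that our flows preserve a volume form.
\end{remark}

We now outline the proof.
A Wilson plug contains two \emph{cores}, which we take to be compact families of closed orbits, and it traps an open set of orbits.
We work with flows in which a single plug traps everything.
Given an open set $U$, we want to perturb such a flow to another one of the same kind whose core orbits all visit~$U$.
Every orbit will then visit $U$, which is an open condition.
There are three steps.

First, a small perturbation opens the plug, and orbits then cross the old cores very slowly.
This leaves time to impose \emph{any} holonomy on them at an arbitrarily small cost (Proposition~\ref{prop:holonomy}).
The mechanism is that of Berger, Gourmelon and Helfter~\cite{BGH}, which follows work of Turaev~\cite{turaev}.
We prove the version we need in Appendix~\ref{app}.

Second, we let the plug overlap itself.
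This is in the spirit of Kuperberg's self-insertion~\cite{kuperberg}, although our overlap leaves the cores intact.
The overlap creates orbits homoclinic to the cores, and a suitable holonomy closes them up into the cores of a new plug of the same shape (Section~\ref{sec:renewal}).

Third, the new cores pass through the old ones, where we control the holonomy, so they can be rerouted (Section~\ref{sec:routing}).
They can be pushed from one piece of the complement of the old plug to the next, but only in one direction.
We therefore need a transversal for which these one-way moves reach every piece.
Such a transversal is built in Section~\ref{sec:disc}.

The flows in question are called \emph{plugged}, see Definition~\ref{def:plugged}.
With the statements of Section~\ref{sec:plugged} at hand, the conclusion is a Baire argument.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The nonsingular vector fields homotopic to the given one form an open subset of a Fr\'echet space.
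Let $\mathcal P$ be the closure, in this open set, of the set of plugged vector fields.
It is a Baire space, and it is nonempty by Lemma~\ref{lem:existence}.
For a nonempty open set $U\subset M$, the condition that every forward orbit meet $U$ is open, since $M$ is compact.
It is dense in $\mathcal P$ by Theorem~\ref{thm:density}.
Letting $U$ run through a countable basis, we see that minimal flows are residual in $\mathcal P$.

By Lemma~\ref{lem:trapped}, the invariant measures of a plugged flow are carried by closed orbits, so its entropy is zero.
Topological entropy is upper semicontinuous in the $C^\infty$ topology~\cite{yomdin,newhouse}.
Hence zero entropy is residual in $\mathcal P$ as well.
\end{proof}

\section{Plugged flows}\label{sec:plugged}

From now on $\dim M=d+1$ with $d\geq3$, and $Y$ is a fixed nonsingular vector field on $M$.
Everything is $C^\infty$, and corners are rounded when necessary.
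Two vector fields are \emph{equivalent} if a diffeomorphism takes the oriented orbits of one to those of the other.

\begin{remark}\label{rmk:box}
Suppose that a vector field is modified in the interior of a flow box, and that all orbits still run from the bottom to the top with the same endpoints as before.
Then the new field is equivalent to the old one by a diffeomorphism supported in the box.
It sends each old segment to the new segment with the same initial point.
\end{remark}

\subsection{Zones and their openings}

Let $D_r\subset\R^{d-1}$ be the closed ball of radius $r$, with coordinates $\rho=(\rho_1,\rho_2,\rho')$.
With $\theta\in\R/\Z$ as first coordinate, put
\[
T=\R/\Z\times D_1,\qquad A=\R/\Z\times D_{1.1},\qquad \hat A=\R/\Z\times D_{1.2},
\]
and let $\To$ be the interior of $T$.
Fix a function $f(\rho,z)=1-\alpha(\rho)\beta(z)$, where $\alpha,\beta$ take values in $[0,1]$ and are supported in $\inte D_{1.1}$ and $(-2,2)$ respectively.
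We require that $\beta$ be even, that $\alpha^{-1}(1)=D_1$ and that $\beta^{-1}(1)=[-1,1]$.

A \emph{pair of zones} for a vector field $X$ consists of disjoint embedded copies $Z_+,Z_-$ of $A\times[-2,2]$ such that on $Z_\pm$ the field $X$ is a positive function times
\[
\mp\partial_\theta+f(\rho,z)\,\partial_z .
\]
The entrance $\{z=-2\}$ and the exit $\{z=2\}$ are both identified with $A$.
The \emph{core} $T\times[-1,1]$ consists of closed orbits.
An orbit entering at a point of $T$ is \emph{trapped}: it converges to a closed orbit of the core.
An orbit entering $Z_\pm$ at $a\notin T$ leaves at $R^{\pm1}(a)$, where
\[
R(\theta,\rho)=(\theta-\tau(\rho),\rho),\qquad \tau(\rho)=\int_{-2}^{2}\Big(\frac1{f(\rho,z)}-1\Big)dz .
\]

An \emph{opening} is a function $\tilde f(\rho,z)>0$ that equals $f$ near the boundary of the zone, is independent of $\rho$ for $\rho\in D_1$, and satisfies $\int_{-2}^2dz/\tilde f\in\Z$ there.
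Let $G$ be the group of time-one maps of compactly supported isotopies of $\To$.
Given an opening and $\psi=(\psi_+,\psi_-)\in G^2$, we denote by $X[\psi]$ any field obtained from $X$ by replacing the model fields with
\[
\mp\partial_\theta+\tilde f\,\partial_z+W_\pm .
\]
Here $W_\pm$ is tangent to the level sets of $z$, is compactly supported in $\To\times(-1,1)$, and is such that an orbit entering $Z_\pm$ at $a\in\To$ leaves at $\psi_\pm(a)$.
The passages through $Z_+$ and $Z_-$ are then $\tilde R\psi_+$ and $\psi_-\tilde R^{-1}$, where $\tilde R$ preserves $\rho$ and is the identity on $T$.
By Remark~\ref{rmk:box}, the equivalence class of $X[\psi]$ depends only on $\tilde f$ and $\psi$.

\begin{proposition}\label{prop:holonomy}
Let $\psi\in G^2$, let $J\subset(-1,1)$ be an open interval, and let $O$ be a neighborhood of the cores.
There are openings and fields $X[\psi]$ arbitrarily $C^\infty$-close to $X$, equal to $X$ outside $O$, with $W_\pm$ supported in $\To\times J$.
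\end{proposition}

\subsection{Cells of a transversal}

By a \emph{transversal} we mean a compact hypersurface $\Gamma$ with boundary, transverse to $Y$, whose interior meets every orbit.
Consider orbit segments with both ends in $\inte\Gamma$.
Such a segment is a \emph{link} if its interior misses $\Gamma$.
It is a \emph{wall} if its interior meets $\Gamma$, but only in $\partial\Gamma$.
The initial points of links form an open subset of $\Gamma$, and a \emph{cell} is a connected component of the space of links.

For cells $c,c'$ we draw an arrow $c\to c'$ if there is a wall which is the endpoint of a path of links in $c$, and which is a limit of segments containing a link of $c'$.
Thus a link of $c$ is slid until the edge of $\Gamma$ cuts it, and one of the pieces is kept.
We say that $c$ \emph{leads to} $c'$ if there is a chain of arrows, possibly empty, from $c$ to $c'$.

\begin{proposition}\label{prop:disc}
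There is a smooth family of transversals $K_t$, $0\leq t\leq1$, diffeomorphic to the $d$-disc, with $K_t\subset\inte K_s$ for $t<s$, and a flow box $Q=B\times[0,1]$ over a closed $d$-ball $B$, with the following properties.
\begin{itemize}
\item[(a)] The bottom and the top of $Q$ lie in $\inte K_0$.
\item[(b)] The rest of $K_t\cap Q$ consists of five horizontal half-balls attached to the side of~$Q$.
They lie over three disjoint half-balls $C^0_t,C^+_t,C^-_t\subset B$.
One of them, the \emph{root}, lies over $C^0_t$.
The other four are the \emph{tips}: two lie over $C^+_t$ and two over $C^-_t$.
\item[(c)] Form cells and arrows using only the links and walls of $K_t$ that miss $\inte Q$.
For each sign, the cell which continues the links between the two tips over $C^\pm_t$ leads to every cell.
\end{itemize}
\end{proposition}

This is proved in Section~\ref{sec:disc}, and we fix these data.
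Let $L_t$ be the closed disc obtained from $K_t$ by cutting off the root.
The face created by the cut is the \emph{root face}.

\subsection{Patterns}

We first fix a model, called the \emph{crossing}, for the self-overlap of the plug.
Embed the slabs $\{|\theta-0.15|\leq0.02\}$ and $\{|\theta-0.5|\leq0.02\}$ of $\hat A$ in $\R^d$ by the orientation-preserving maps
\[
\mu(\theta,\rho)=(100\theta-15,\ \rho_1,\ \rho_2,\ \rho'),\qquad
\nu(\theta,\rho)=(-\rho_1,\ 100\theta-50,\ 1.9+\rho_2,\ \rho').
\]
Their images are two perpendicular round tubes that overlap slightly.
The convex set $\Lambda=\mu(\To)\cap\nu(\To)$ is the \emph{lens}.

The two rays $\{(\pm u,\pm u,0.95,0):u\geq\sqrt{1-0.95^2}\}$ start on the rim of the lens and move away from both tubes.
Let $N^\pm$ and $N_0^\pm$ be their closed neighborhoods of radii $0.02$ and $0.01$, both cut off perpendicularly at $u=1.5$.
We call them the \emph{needles} and the \emph{inner needles}.
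Note that
\begin{equation}\label{eq:radii}
\begin{aligned}
\mu(a)\in\nu(\hat A)\cup N^+\cup N^-\ &\Rightarrow\ \rho_2(a)\geq0.7,\\
\nu(a)\in\mu(\hat A)\cup N^+\cup N^-\ &\Rightarrow\ \rho_2(a)\leq-0.7.
\end{aligned}
\end{equation}
Points with $\rho_2<0.7$ are called \emph{plain}.

\begin{definition}
A \emph{pattern} consists of numbers $0<t<s\leq1$ and the following data.
\begin{itemize}
\item[(I)] An identification of $L_s$ with a half-ball in $A\cap\{0.7<\theta<0.8,\ |\rho_2|<0.5\}$, cut off from $A$ by the root face, such that $L_s\cap T=L_t$ is a half-ball cut off from $T$.
We write $A'$ for the closure of $A\setminus L_s$.
\item[(II)] Identifications of the pairs $(C_s^\pm,C_t^\pm)$ with $(N^\pm,N_0^\pm)$, under which the flat ends of the needles correspond to the faces in $\partial B$.
\item[(III)] An immersion $\pi:A'\sqcup N^+\sqcup N^-\to B$ which identifies two points exactly when they have the same image in the crossing.
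At the root face and near the flat ends of the needles it is the projection of $Q$ to $B$, and these three faces form $\pi^{-1}(\partial B)$.
\end{itemize}
\end{definition}

A pattern assigns words in the letters $a^+,a^-$, $a\in A$, to the orbits of $Y$.
Write $\br a=a^+a^-$.
For $b\in B$ put
\begin{equation}\label{eq:word}
w(b)=a^+\ \br{c_1}\br{c_2}\ \br{a'}\ \br{c_3}\br{c_4}\ a^- .
\end{equation}
Here $a'$ is the preimage of $b$ in the slab of $\nu$, and $a$ is its preimage in the rest of $A'$.
The points $c_1,c_2\in L_s$ are those of the lower and upper tip over the preimage of $b$ in $N^+=C^+_s$, and $c_3,c_4$ are defined likewise with $N^-$.
Letters whose preimage does not exist are omitted.
The points occurring between $a^+$ and $a^-$ are the \emph{children} of $a$.
By~\eqref{eq:radii} and~(I),
\begin{equation}\label{eq:plain}
\text{children are plain, and plain points have no children.}
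\end{equation}
The \emph{itinerary} of an orbit of $Y$ records $w(b)$ for each crossing of $\inte Q$ over $b$, and $\br a$ for each other intersection $a$ with $L_s$.
Every letter thus has a well-defined successor.

\begin{definition}\label{def:plugged}
A nonsingular vector field $X$ is \emph{plugged} if it has a pair of zones and a pattern with the following two properties.
\begin{itemize}
\item[(i)] Every orbit meets $Z_+\cup Z_-$ at arbitrarily large positive and negative times.
\item[(ii)] If $a_2^{\epsilon_2}$ is the successor of $a_1^{\epsilon_1}$, then the orbit leaving $Z_{\epsilon_1}$ at $a_1$ next meets the zones when it enters $Z_{\epsilon_2}$ at $a_2$.
\end{itemize}
\end{definition}

A field equivalent to a plugged field is plugged.

\begin{lemma}\label{lem:existence}
The field $Y$ is homotopic to a plugged field.
\end{lemma}

\begin{proof}
Embed the crossing in $B$ so that the needles become $C_s^\pm$.
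Join the two slabs by thin tubes to form an immersed copy of $A$, and stretch a finger from it through the root face until it fills $L_s$.
Since $d\geq3$, this can be done without further overlaps, and it gives a pattern.

Now choose two disjoint embeddings $A_+,A_-$ of $A$ transverse to $Y$.
Outside $Q$ they are two nearby parallel copies of $L_s$.
Inside $Q$ they are graphs over $\pi$, with heights in the order~\eqref{eq:word}.
The orbits of $Y$ meet $A_+$ and $A_-$ according to their itineraries.
Around $A_\pm$ take a thin flow box $A\times[-2,2]$ with coordinates $(\bar\theta,\rho,z)$, and put $\theta=\bar\theta\mp z$.
Then $Y$ is a positive multiple of $\mp\partial_\theta+\partial_z$.
Deform the coefficient of $\partial_z$ linearly from $1$ to~$f$.
\end{proof}

\begin{lemma}\label{lem:trapped}
Every orbit of a plugged field converges to a closed orbit in a core, both in the future and in the past.
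\end{lemma}

\begin{proof}
Suppose that a forward orbit crosses the zones infinitely often.
When it enters $Z_+$ at a plain point $a$, it next enters $Z_-$ at $R(a)$ and leaves at $a$.
When it enters $Z_+$ at any point $a$, it therefore runs through the children of $R(a)$, which are plain, and again leaves $Z_-$ at $a$.
By~\eqref{eq:plain}, the orbit at some time enters $Z_+$ at a point which is not a child.
From then on it follows the outermost letters of the itinerary of an orbit of $Y$.
That orbit meets $K_0\setminus\inte Q\subset T$, so ours is trapped, a contradiction.
The past is symmetric.
\end{proof}

\subsection{Cells of a plugged field}

Let $X$ be plugged.
A \emph{link} of $X$ is an orbit segment from the exit of a zone to the entrance of a zone, with both ends in $\To$.
The initial points of links form an open set, and \emph{cells} are again the components of the space of links.

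Let $h=\nu^{-1}\mu$.
If $\mu(a)\in\Lambda\setminus N_0^+$, there is a link from the exit of $Z_+$ at $a$ to the entrance of $Z_+$ at $h(a)$.
These links lie in one cell $H_+$.
Similarly, if $\mu(a)\in\Lambda\setminus N_0^-$, there is a link from the exit of $Z_-$ at $h(a)$ to the entrance of $Z_-$ at $a$, and these lie in one cell $H_-$.
By a \emph{cube} we mean an embedded copy of $D_1\times[-1,1]$ in a cell.

\begin{proposition}\label{prop:renewal}
There are $\varphi\in G$ and cubes $I_\pm\subset H_\pm$ such that, for every opening, $X[\varphi,\varphi^{-1}]$ is plugged, and its two cores are the unions of the orbits through the links of $I_+$ and of $I_-$.
\end{proposition}

\begin{theorem}\label{thm:density}
Let $X$ be plugged and let $U\subset M$ be open and nonempty.
There are plugged fields, arbitrarily $C^\infty$-close to $X$, all of whose forward orbits meet $U$.
\end{theorem}

\section{From the overlap to a new plug}\label{sec:renewal}

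In this section we prove Proposition~\ref{prop:renewal}.

\subsection{The new annulus}

The new copy of $\hat A$ will be a tube in $\To$ whose two ends are glued by $h$.
We write points of $[0,1.1]\times D_{1.2}$ as $p=(x,\rho)$, and also regard them as points of $\hat A$ by reducing $x$ modulo~$1$.
We say that $a\in A'$ \emph{lies over} $y\in C_s^\pm$ if $\pi(a)=\pi(y)$.

\begin{lemma}\label{lem:tube}
There are $0<t'<s'<s''<t$, new identifications of $(C^\pm_{s'},C^\pm_{t'})$ with $(N^\pm,N_0^\pm)$, and an embedding $j:[0,1.1]\times D_{1.2}\to\To$ with the following properties.
\begin{itemize}
\item[(J1)] $h(j(p))=j(q)$ if and only if $q=p+(1,0)$ or $\mu(p)=\nu(q)$.
The map $j$ sends the slab of $\mu$ into $\mu^{-1}(\Lambda)$, the slab of $\nu$ into $\nu^{-1}(\Lambda)$, and $\{x\leq0.1\}$ into $\mu^{-1}(\Lambda\setminus(N^+\cup N^-))$.
\item[(J2)] $j(p)$ lies over $y\in C^\pm_{s'}$ if and only if $y=\mu(p)$ or $y=\nu(p)$ under the new identifications.
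\item[(J3)] The images of $\{|\rho|\leq1\}$, $\{|\rho|\leq1.1\}$ and $\{|\rho|\leq1.2\}$ meet $L_s$ in $L_{t'}$, $L_{s'}$ and $L_{s''}$ respectively.
Their preimages are half-balls in $\{0.7<x<0.8,\ |\rho_2|<0.5\}$.
\item[(J4)] If $j(p)$ lies over $C^\pm_{s''}$, then $p$ is in the slab of $\nu$ or is not plain.
\end{itemize}
\end{lemma}

\begin{proof}
In $\Lambda\setminus(N^+\cup N^-)$ place a small homothetic copy of the crossing, with its needles, and a small cylinder disjoint from it.
Define $j$ on $\{x\leq0.1\}$ and on $\{x\geq1\}$ by lifting the cylinder with $\mu^{-1}$ and $\nu^{-1}$ respectively.
Define it on the slabs of $\mu$ and $\nu$ by lifting the two small tubes with $\mu^{-1}$ and $\nu^{-1}$ respectively.
All four pieces can be taken to preserve orientation, so they can be joined by three thin tubes in $\To\setminus L_s$.
Take these along arcs whose images under $\pi$ are embedded and disjoint, and miss the needles and the pieces already placed.
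This is possible since $d\geq3$, and it gives (J1).

Take $t'<s'<t$ close to $t$, so that $C^\pm_{t'}$ still protrudes into $\Lambda$.
Inside $\Lambda$, join the flat end of each small needle to the boundary of $C^\pm_{s'}$ by a thin tube which avoids everything else, and continue the small inner needle through it to $C^\pm_{t'}$.
The pair $(C^\pm_{s'},C^\pm_{t'})$ has now acquired a finger.
A diffeomorphism of $\Lambda$ supported near the two fingers retracts them.
Apply it to $j$, in both $\mu^{-1}(\Lambda)$ and $\nu^{-1}(\Lambda)$.
This preserves (J1) and gives (J2).
By compactness, (J4) holds if $s''$ is close to $s'$.

Finally, starting near a point with $x=0.75$, $\rho_2=0$ and $|\rho|=1$, push a finger of the three nested tubes along a generic arc to the root face.
Expand it beyond that face until it fills the three nested discs $L_{t'},L_{s'},L_{s''}$.
This gives (J3).
\end{proof}

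Choose an increasing diffeomorphism $u$ of $\R$ with $u(x)=x-10$ for $x\leq1.02$ and $u(x)=x+10$ for $x\geq1.08$.
For $|\rho|\leq1.15$ let $F_\rho$ be the time-one map of $f(\rho,z)\partial_z$, written in the coordinate $x=u^{-1}(z)$.
For larger $|\rho|$, interpolate convexly to $F_\rho(x)=x+1$ near $|\rho|=1.2$.
Put $F(x,\rho)=(F_\rho(x),\rho)$.
Then $F_\rho(x)\geq x$, with equality only on $\{|\rho|\leq1,\ |u(x)|\leq1\}$, and $F_\rho(x)=x+1$ unless $0.02<x<1.08$.
Hence
\[
\varphi(j(p))=j\big(F(p)-(1,0)\big),
\]
extended by the identity, defines an element $\varphi\in G$.

Fix any opening, and put $X'=X[\varphi,\varphi^{-1}]$ and $\Phi=\tilde R\varphi$.
The orbits of $X'$ obey a recursive rule.
An orbit entering $Z_+$ at $a$ leaves at $\Phi(a)$.
It treats each child of $\Phi(a)$ in turn by the same rule.
If this ends, it enters $Z_-$ at $\Phi(a)$ and leaves at $a$.

\subsection{The new zones}

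By (J1), as long as $F(p)$ has $x\leq1.1$, an entrance into $Z_+$ at $j(p)$ is directly followed by an entrance at $j(F(p))$.
Call a maximal sequence of such entrances a \emph{run}.
If it starts at $j(p)$, then $p$ is its \emph{input}, and has $x<1$.
If its last exit from $Z_+$ is at $j(q)$, then $q$ is its \emph{output}, and has $x>0.1$.
The coordinate $\rho$ is constant along a run.
On its way back the orbit leaves $Z_-$ at the same points in the reverse order.

On the part $j(\{|u(x)|\leq6,\ |\rho|\leq1.15\})$ of the entrance of $Z_+$, the return map of $X'$ is the time-one map of $f\partial_z$, where $z=u(x)$.
The orbits through this set therefore form part of the suspension of that map.
So there are coordinates $(\vartheta,\rho,z)$, with $\vartheta\in\R/\Z$ vanishing on the section, in which $X'$ is a positive multiple of $\partial_\vartheta+f\partial_z$.
Put $\theta=-\vartheta$ and
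\[
Z'_+=\{|\rho|\leq1.1,\ |z|\leq2\}.
\]
On the corresponding part of the exit of $Z_-$ the return map is $F^{-1}$.
Since $f$ is even in $z$, this is the time-one map of $f\partial_z$ for $z=-u(x)$.
With $\theta=\vartheta$ we obtain $Z'_-$ in the same way.
Thus $Z'_\pm$ is a pair of zones for $X'$.
Their cores are swept out by cubes $I_\pm\subset H_\pm$, which do not depend on the opening.

Where $f=1$, the function $\theta\pm z$ is constant along orbits.
Moreover $u(x)\equiv x$ modulo $1$ for $x\leq1$ and for $x\geq1.1$.
It follows that a run with input $p$ and $|\rho|\leq1.1$ enters $Z'_+$ at $p\in A$, and that an orbit leaving $Z'_+$ at $q$ ends its run with output $q$.
The same holds for $Z'_-$ on the way back.
A run with $|\rho|>1.1$ is finite and misses the new zones.

\subsection{The new pattern}

To find the transitions of $X'$ between the new zones, follow its orbits, but let them leave each new zone at the point where they entered it.
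Then a run with input $p\in A$ has output $p$, and contributes the new letters $p^+\cdots p^-$.
Other runs, and old letters outside the image of $j$, contribute no new letters of their own.

A run started by a point of $L_s$ has $|\rho_2|<0.5$, by (J3).
A run started by $h(j(q))$, where $q$ is an output, has $\rho_2\leq-0.7$, by (J1) and~\eqref{eq:radii}.
If an output $q$ is plain, then no child of $j(q)$ lies in the image of $j$, by (J1) and (J4).
Together with~\eqref{eq:plain}, this shows that the recursion ends, with at most two runs nested in one another.

An intersection $a$ of an orbit of $Y$ with $L_s$ thus produces the new word $\br{j^{-1}(a)}$ if $a\in L_{s'}$, and nothing otherwise.
We identify $L_{s'}$ with a half-ball in the new copy of $A$ by $j^{-1}$.

Now consider the old word $w(b)$.
The old points of $A'$ visited in it form a chain $a_0,\ a_1=h\Phi(a_0),\dots$, and each may be accompanied by a pair of tip points.
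At most one member of the chain precedes the first run in it.
If the chain contains no run, the only possible new letters are those of one pair of tip points.
Otherwise the new letters come from three sources:
\begin{enumerate}
\item the first run of the chain;
\item tip points accompanying the start of that run;
\item children of $j(q)$, where $q$ is its output.
\end{enumerate}
By (J1), (J2) and~\eqref{eq:radii}, source (2) requires $\rho_2\leq-0.7$ along the run and source (3) requires $\rho_2\geq0.7$.
So they never occur together.
In both cases (J1) and (J2) say that the new letters are exactly those belonging to one point of the new crossing, and they come in the order~\eqref{eq:word}.

Each point of the new $A'$, and each point of the new tips, occurs in the word over exactly one $b\in B$.
Define $\pi'$ by sending it to this $b$.
The map $\pi'$ is locally a composition of $\pi$ with $j$, $h^{-1}$ and $\Phi^{-1}$, so it is an immersion.
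It agrees with $\pi$ near $\partial B$, and we have just seen that its identifications are those of the crossing.
We have a pattern with parameters $t'<s'$, for which $X'$ satisfies (ii) of Definition~\ref{def:plugged}.

It remains to check (i).
Every orbit of $X'$ crosses the old zones infinitely often.
Suppose that a forward orbit misses $Z'_+\cup Z'_-$.
All its runs, and all its returns along runs, are then finite.
As in Lemma~\ref{lem:trapped}, it eventually follows the outermost letters of an old itinerary.
So it enters $Z_+$ at a point of $L_0\subset L_{s'}$, and from there it enters $Z'_+$, a contradiction.
The past is symmetric.
This proves Proposition~\ref{prop:renewal}.

\section{Finding cores that visit an open set}\label{sec:routing}

Our aim in this section is Theorem~\ref{thm:density}.
Fix a plugged field $X$.

\subsection{Reaching every cell}

An orbit entering $Z_+$ at a plain point $a\notin T$ leaves $Z_-$ at $a$.
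For a plain point $a\in T$ we impose the same rule and call it a \emph{skip}.
A \emph{broken segment} is an orbit segment with finitely many skips.
For plain $a\in\To$ there is a \emph{short link} from the exit of $Z_+$ at $a$ to the entrance of $Z_-$ at $a$.
We regard it as contained in the skip.

A \emph{wall} of $X$ is a broken segment from an exit to an entrance, with both ends in $\To$, which has at least one skip and has all its skips in $\partial T$.
Arrows between cells are defined as for transversals, using broken segments.

\begin{proposition}\label{prop:reach}
Each of $H_+$ and $H_-$ leads to every cell of $X$.
\end{proposition}

\begin{proof}
Slide a link of $H_\pm$ in the lens until it reaches $\partial N_0^\pm$.
This gives an arrow to the cell of the links between the two tips over $C^\pm_t$.
The links, walls and arrows of $K_t$ that miss $\inte Q$ correspond to links, walls and arrows of $X$.
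So by Proposition~\ref{prop:disc}(c) we reach all cells containing such a link.
The short links lie in one cell, which is reached from any wall.

The remaining links come from the words $w(b)$.
Let $T'=T\cap\{\rho_2\geq0.6\}$.
The map $\pi$ embeds $A\cap\{\rho_2\geq0.6\}$.
On its image, away from $\pi(T')$, consider the rotation by $-\chi(\rho_2)\tau(\rho)$, where $\chi=0$ near $0.6$ and $\chi=1$ on $[0.7,\infty)$.
It extends by the identity to a diffeomorphism $R'$ of $B\setminus\pi(T')$.
For $b\notin\pi(T')$ there is a broken segment from the letter of the bottom of $Q$ over $b$ to that of the top over $b$.
Its skips are the points of $T$ that occur in $w(R'(b))$.
We label it by $R'(b)$.

The segments without skips are labelled by $B\setminus\Sigma$, where
\[
\Sigma=\pi\big((T\cap A')\sqcup N_0^+\sqcup N_0^-\big).
\]
The set $\Sigma$ has the homotopy type of a graph and meets $\partial B$ in three discs.
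Hence $\Sigma\cup\partial B$ has the homotopy type of a wedge of $S^{d-1}$ and circles.
Since $d\geq3$, Alexander duality shows that $B\setminus\Sigma$ is connected.
These segments thus lie in one cell.
It contains links over $\partial B$, so it has been reached.

The inner needles only make small dents in the four regions cut out by $\mu(T)$ and $\nu(T)$.
Any other label can therefore be joined to $B\setminus\Sigma$ by a path in $B\setminus\pi(T')$ which first leaves the inner needle, if it starts in one, then leaves $\pi(T)$, and never enters either.
Read backwards, this path is a chain of arrows to each link contained in the corresponding segment.

Finally let $a$ be in the interior of $T'$.
The links from the bottom of $Q$ to $a^+$, and from $a^-$ to the top, lie in the same cells as those with $0.5<\rho_2(a)<0.6$, which were just treated.
The broken segment from $a^+$ to $a^-$ can be deformed to a short link by moving $a$ in $\To$, first out of the inner needle and then out of the lens.
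Read backwards, this is again a chain of arrows.
We have treated a dense set of links, and cells are open.
\end{proof}

\subsection{Moving the cores}

Say that $\psi\in G^2$ \emph{carries} a pair of cubes $(I_+,I_-)$ if the following holds for every opening which agrees with $f$ outside a small enough neighborhood of the cores: $X[\psi]$ is plugged, and its cores are the unions of the orbits through the links of $I_+$ and of $I_-$.
This makes sense, because a compact set of links of $X$ is unaffected by such openings.

\begin{lemma}\label{lem:move}
For every nonempty open set $V$ of links, some $\psi\in G^2$ carries a pair of cubes contained in $V$.
\end{lemma}

\begin{proof}
Suppose that $\psi$ carries $(I_+,I_-)$.
Consider a continuous family of broken segments running from an open set $\Omega\subset\To$ in the exit of a zone to an open set $g(\Omega)\subset\To$ in the entrance of a zone, where $g$ is the holonomy.
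Assume that their skips avoid $\Omega$, $g(\Omega)$ and the supports of $\psi_\pm$.
The same opening is used in both zones, so the passages through $Z_+$ and $Z_-$ cancel at each skip, and at all plain points outside $T$.
Hence, over any compact subset of $\Omega$, the family becomes an embedded flow box of $X[\psi]$ with holonomy $g$, for every opening as above.

Let $\xi$ be the time-one map of a compactly supported isotopy of $\Omega$.
Postcompose the holonomy of the first zone with $\xi$, and precompose the holonomy of the last zone with $g\xi^{-1}g^{-1}$.
This gives a new element $\psi'\in G^2$.
The two changes can be made just before the exit and just after the entrance, hence within a slightly longer flow box, and there they cancel.
By Remark~\ref{rmk:box}, $X[\psi']$ is equivalent to $X[\psi]$.
The equivalence takes the orbit through the segment starting at $a\in\Omega$ to the orbit through the segment starting at $\xi(a)$, and it fixes the links outside the box.
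We call this operation a \emph{move}.

If $\Omega$ is the cell $c$ containing $I_+$, there are no skips.
So a move can take $I_+$ into any nonempty open subset of $c\setminus I_-$.
It can be chosen to fix $I_-$, since a cube does not disconnect a cell.

Now let $c\to c'$ be an arrow.
Choose a path of links in $c\setminus I_-$ from $I_+$ to the corresponding wall.
The endpoints of the segments in this path and in $I_+$ form a compact subset of $\To$.
Let $C\subset\To$ be a compact neighborhood of this set and of the supports of $\psi_\pm$.
The skips of the wall lie in $\partial T$.
So if $\Omega$ is a small ball around its initial point, the broken segments starting in $\Omega$ have their skips outside $C$, and contain no link of~$I_-$.
A first move, supported near $I_+$ and the path, takes $I_+$ into $\Omega\cap c$ and keeps the supports in $C$.
A second move, over $\Omega$, takes it into a small open set of segments which contain a link of $c'$.
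These links form a cube in $c'$, and we take it as the new $I_+$.

Start from Proposition~\ref{prop:renewal}.
By Proposition~\ref{prop:reach}, finitely many moves bring $I_+$ into $V$.
Then do the same for $I_-$, keeping $I_+$ fixed.
(If $V$ lies in the initial cube $I_-$, first move that cube off part of $V$.)
\end{proof}

\subsection{Proof of Theorem~\ref{thm:density}}

We claim that there are a nonempty open set $V$ of links, an interval $J$ and a neighborhood $O$ with the following property.
For every field $X[\psi]$ as in Proposition~\ref{prop:holonomy} that is close enough to $X$, each orbit containing a link of $V$ meets $U$.

The orbits of $X$ which enter or leave a zone through $\partial T$ form a meagre set.
By Lemma~\ref{lem:trapped}, the links, prolonged into the zones at both ends, are therefore dense in the complement of the cores.
If $U$ is not contained in the cores, one of these prolonged links meets $U$.
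We take for $V$ a small neighborhood of it, and take $O$ small.

Otherwise $U$ contains a product of an interval in $\theta$, a ball $D\subset\inte D_1$ and an interval $J'\subset(-1,1)$ in one of the zones.
Shrinking $J'$, we can take $J$ above it.
Let $V$ be a small open set of links which enter that zone with $\rho\in D$.
Their orbits keep $\rho\in D$ while crossing $J'$.
If $\tilde f$ is small on the core, they make a full turn in $\theta$ during that time, and so they meet $U$.
This proves the claim.

Let $\psi$ be given by Lemma~\ref{lem:move}, and apply Proposition~\ref{prop:holonomy} with $O$ small enough.
We obtain plugged fields arbitrarily close to $X$ in which every core orbit meets $U$.
By Lemma~\ref{lem:trapped}, every forward orbit meets $U$.
\qed

\section{Constructing the transverse disc}\label{sec:disc}

Here we prove Proposition~\ref{prop:disc}.
The decomposition into links and walls is that of a flow-spine~\cite{ishii}.
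The difficulty comes from cells which no arrow enters.
They are analogous to the sink discs of a branched surface~\cite{li}, and we remove them by a local modification.

\subsection{General position}

Call a transversal $\Gamma$ \emph{regular} if each wall can be moved in some direction which takes all its interior intersection points out of $\Gamma$, transversely to $\partial\Gamma$.

\begin{lemma}\label{lem:stable}
A regular transversal has finitely many cells.
If one of them leads to all cells, then so does its continuation for every $C^1$-close transversal.
\end{lemma}

\begin{proof}
Near a wall, the links form an intersection of finitely many epigraphs with respect to the chosen direction.
This set is connected, so exactly one cell accumulates on the wall through whole links.
Take any segment near the wall and slide it in that direction.
Its intersections with $\Gamma$ disappear one after another, and no new ones appear.
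Hence that cell leads to the cell of every link contained in the segment.
All of this remains true, uniformly near the wall, for $C^1$-close transversals.

For the transversals constructed below, the walls form a finite stratified set, so the number of cells is finite; we include this tameness in the meaning of \emph{regular}.
By compactness, $M$ is covered by finitely many neighborhoods of links and walls as above.
Thus every cell of a nearby transversal is reached from one of finitely many fixed links.
These are reached from the given cell by finitely many compact paths of links and finitely many arrows, and all of them persist.
\end{proof}

Let $\gamma$ be an embedded arc, nowhere tangent to $Y$, which leaves $\partial\Gamma$ tangentially to $\Gamma$.
Suppose that it is otherwise disjoint from $\Gamma$, except that it may end on $\partial\Gamma$ in the same way.
\emph{Adding a strip} along $\gamma$ means adding to $\Gamma$ a thin neighborhood of $\gamma$ in a hypersurface transverse to $Y$.

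\begin{lemma}\label{lem:strip}
Add a sufficiently thin strip to a regular transversal along a generic arc.
The result is regular.
The links of an old cell which miss the strip form one cell, the old arrows persist, and every other cell is reached from an old one.
\end{lemma}

\begin{proof}
The space of orbit segments has dimension $d\geq3$.
So generically no link or wall meets $\gamma$ twice.
We may also assume that $\gamma$ crosses the set of walls transversely, at points where that set is a single hypersurface.
The segments meeting the strip then form a thin tube around an arc.
Such a tube disconnects no cell, and covers no component of the smooth part of the set of walls.
Any segment in it can be slid out sideways, parallel to the wall if there is one.
The sideways direction is independent of the normal to that wall, which gives regularity.
\end{proof}

Choose a transversal $\Gamma_0$ consisting of finitely many disjoint discs.
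After a small perturbation, the boundary hypersurfaces met by any wall are in general position when projected along it.
Then $\Gamma_0$ is regular.
Fix one of its cells $c_0$.

\subsection{Drains}

Let $D$ be a disc of $\Gamma_0$.
We work in a thin flow box just below $D$, and describe sheets by their projections to $D$ and their heights.
For each cell $c$ ending on $D$, choose a small ball among the endpoints of the links of $c$.
For $c_0$ choose two disjoint balls.
In each ball take coordinates $(v,y)\in\R^2\times\R^{d-2}$ in which it has radius $100$.
Choose a \emph{pin}: a generic arc in $D$ which leaves the origin along a $y$-axis and runs to $\partial D$, avoiding the other pins and balls.

Below $D$ we insert the following sheets, listed from the lowest to the highest.
\begin{itemize}
\item For each ball, a \emph{patch} $E'$.
It is the union of $\{|v|\leq9,\ |y|\leq2\}$ and a thin neighborhood of the pin.
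\item One sheet $E$.
It is obtained from $D$ by removing, for each ball, the set $\{|v|<11,\ |y|<1\}$ and a thinner neighborhood of the pin.
\item For each ball, a \emph{lid} $P$.
It is a ramp over $\{8\leq|v|\leq12,\ |y|\leq2\}$ along which $\arg v$ runs from $0$ to $2\pi+1$.
It descends slightly, so that its end passes under its beginning.
\end{itemize}
All these sheets are discs.
For $E$, note that each removed set is a standard neighborhood of a $2$-disc joined to $\partial D$ by an arc, and so is only a dent.

The sheets $E$ and $E'$ together cover $D$, except for the \emph{slots}
\[
\{9<|v|<11,\ |y|<1\}.
\]
The links which pass through a slot and end on its lid form one cell, which we call a \emph{drain} of~$c$.
The lid is a disc and has a free edge inside the slot, which we will use to prolong the drain.

The new transversal is regular.
Indeed, the new edges met by a single wall are either transverse to each other and to the old ones, or parallel with the same outer side.
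Its cells are as follows.
\begin{enumerate}
\item The old cells, whose links now end on $E$.
They remain connected and keep their arrows, as in Lemma~\ref{lem:strip}.
\item Links ending on $E'$, and links from $E'$ to $E$.
These are reached from the old cells across $\partial E'$.
\item Links from $E$ to $D$.
They form one cell, because the lids and pins do not separate $D$.
It is reached across $\partial D$.
\item Links from a patch $E'$ to $D$.
They form one cell, which runs along the pin and is reached across $\partial D$.
\item Links from $E$ or $E'$ to $P$, from $P$ to itself, and from $P$ to $D$.
These are reached from (3) and (4) across $\partial P$.
\item The drains.
\end{enumerate}
A drain of $c$ has an arrow to $c$, across the edge $|v|=11$ of $E$.
Perform this modification on every disc of $\Gamma_0$.
Then \emph{every cell is reached from a drain}.

\subsection{Connecting the drains}

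Let $Q=B\times[0,1]$ be the flow box swept out by a small ball of links of $c_0$.
All arcs below are generic, and avoid $Q$ unless stated otherwise.

Consider a drain, with lid $P$, whose links start on the disc $D'$.
Take an arc which leaves the center of the lower end of $P$, advances a little along the slot, and descends through it to just above $D'$.
Let it run just above $D'$ until it passes over $\partial D'$, and then continue through $M$.
Add a strip along this arc.
From $\partial D'$ onwards, also add a parallel strip immediately below the first one, attached to $D'$.

The links from $D'$ to the upper strip, and the links between the two strips, belong to the drain.
Lemma~\ref{lem:strip} applies to the upper strip.
The lower strip has the same outline, and its only effect is to prolong the drain.
Every cell through which the doubled strip passes acquires an arrow to the drain.

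The complement of finitely many disjoint discs in $M$ is connected, so the doubled strip may be led anywhere.
For each cell $c\neq c_0$, lead the strip of its drain into $c_0$ and stop there.
Lead the strips of the two drains of $c_0$ to the side of $Q$, and let them end in $Q$ as the tips.
Each of these two drains leads to $c_0$, and $c_0$ leads to all drains.
So each of the two leads to every cell.

The transversal is still a union of disjoint discs.
Join them by strips into a single disc, and add one more strip, ending in $Q$ as the root.
Call the result $K_1$, and let $K_t$ be obtained by removing thin collars from it.
By Lemmas~\ref{lem:strip} and~\ref{lem:stable}, each of the two special drains leads to all cells of $K_t$.

Properties (a) and (b) of Proposition~\ref{prop:disc} hold by construction.
For (c), note that $\partial B$ minus three disjoint discs is connected.
Hence no cell is disconnected when the links meeting $\inte Q$ are discarded.
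Every arrow given by a wall in $Q$ is also given by a wall along the same strip just outside $Q$.
This proves Proposition~\ref{prop:disc}.

\appendix

\section{Large holonomies from small perturbations}\label{app}

We prove Proposition~\ref{prop:holonomy}.
The strategy, which is to show that the realizable maps form a closed set and to compute its Lie algebra, is that of~\cite{BGH}.

Consider fields $\pm\partial_\theta+g(z)\partial_z+W$ on $\To\times J$, where $J$ is a compact interval.
Here $g>0$ is constant near $\partial J$, and $W$ is horizontal and compactly supported in the interior.
We measure the holonomy in the frame which rotates with the flow of $\pm\partial_\theta+g\partial_z$.
In this frame $W=g(z)V_z$, and the holonomy is obtained by integrating the $z$-dependent field $V_z$.

Call $\psi\in G$ \emph{cheap} if, for both signs and all $J$, $r$ and $\epsilon$, it is such a holonomy with $\|g\|_{C^r},\|W\|_{C^r}<\epsilon$.
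We use three facts.
\begin{enumerate}
\item Realizations on disjoint subintervals can be concatenated.
One interpolates $g$ between small constants in the gaps.
This changes each $W$ by a constant rotation, which preserves its norm.
\item The flow of a compactly supported $\theta$-independent field $V$ is cheap.
Take $g$ to be a small constant and $W=g\,b(z)V$, with $b$ a fixed bump function.
\item Given $J$, $r$, $\epsilon$ and a compact set $C\subset\To$, every $\psi$ supported in $C$ and close enough to the identity can be realized within these bounds.
Take $g=\epsilon/2$, and let $V_z$ generate the straight-line isotopy from the identity to $\psi$, made stationary near $\partial J$.
\end{enumerate}
By (1), products of cheap maps are cheap.
Suppose that cheap maps $\psi_k$ converge to $\psi$ in $C^\infty$, with supports in a fixed compact set.
Then $\psi$ is cheap.
Indeed, reserve a subinterval for (3), take $k$ so large that $\psi\psi_k^{-1}$ can be realized there, and realize $\psi_k$ on an earlier subinterval.

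\begin{lemma}
Every element of $G$ is cheap.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the set of compactly supported vector fields on $\To$ whose flows are cheap at all times.
It is closed under $C^\infty$-limits with supports in a fixed compact set.
It is a vector space, by the Trotter product formula.
It is invariant under the flows of its elements, so it is a Lie algebra.

Identify $\To$ with $\R/\Z\times\R^{d-1}$, and write $\partial_i=\partial_{\rho_i}$.
Let $\kappa$ be the time-one map of $k(\theta)\partial_i$, for some function $k$.
We claim that $\kappa_*V\in\mathfrak g$ for every $V\in\mathfrak g$.
Let $c_\lambda$ be the time-one map of a compactly supported $\theta$-independent field, equal to $(\theta,\rho)\mapsto(\theta,\lambda\rho)$ on a set containing $\supp V$ and $\kappa(\supp V)$.
Let $\kappa_\lambda$ be the time-one map of $\lambda\chi(\rho)k(\theta)\partial_i$, where $\chi$ is a fixed cutoff function equal to $1$ near $0$.
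As $\lambda\to0$, the maps $\kappa_\lambda^{\pm1}$ tend to the identity, while $c_\lambda^{-1}\kappa_\lambda c_\lambda$ agrees with $\kappa$ near $\supp V$.
So the flow of $\kappa_*V$ is the conjugate of the flow of $V$ by $c_\lambda^{-1}\kappa_\lambda c_\lambda$.
This is a product of seven maps, and we reserve a subinterval for each.
For small $\lambda$, the two factors $\kappa_\lambda^{\pm1}$ are realized by (3).
The other five are cheap.
This proves the claim.

Differentiating, we get $[k(\theta)\partial_i,\mathfrak g]\subset\mathfrak g$.
Let $a(\rho)$ and $b(\rho)$ denote compactly supported functions.
By (2), $\mathfrak g$ contains $[k\partial_i,b\,\partial_i]=k\,(\partial_ib)\,\partial_i$.
Choose $b$ with $\partial_ib=\rho_i$ near $\supp a$.
For $l\neq i$ we find that $\mathfrak g$ contains
\[
[k\partial_i,\ \rho_ia\,\partial_l]-[k(\partial_ib)\partial_i,\ a\,\partial_l]=k\,a\,\partial_l .
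\]
Since $d-1\geq2$, this covers every $l$.
Next choose $b=\rho_1$ near $\supp a$.
Then $\mathfrak g$ contains
\[
[k\,a\,\partial_1,\ b\,\partial_\theta]+k'ab\,\partial_1=k\,a\,\partial_\theta .
\]
By Fourier expansion in $\theta$, the algebra $\mathfrak g$ contains all compactly supported fields.
Finally, every element of $G$ is a limit of products of flows of such fields, with supports in a fixed compact set.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:holonomy}]
Realize $\psi_+$ in $Z_+$ on one subinterval of $J$, with $W_-=0$ there.
Realize $\psi_-$ in $Z_-$ on another, with $W_+=0$ there.
Use the same function $g$ in both zones.
Extend it to a small nonnegative function which is positive on $[-1,1]$ and supported near that interval.
Put $\tilde f=f+\chi(\rho)g(z)$, where $\chi\geq0$ is a fixed cutoff function equal to $1$ on $D_1$ and supported near it.

Lowering $g$ towards zero on a third subinterval makes $\int dz/\tilde f$ increase continuously to infinity for $\rho\in D_1$.
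So we can make this integral an integer.
The rotating frame then agrees with the fixed one at the exit, and the holonomies are $\psi_+$ and $\psi_-$.
\end{proof}

\end{document}
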